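\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\tH}{\widetilde H}
\newcommand{\tZ}{\widetilde Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Pen}{Pen}

\begin{document}

\title{Surface order behavior of the free energy of a jellium}
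\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the partition function of $N$ Coulomb charges in a uniform background,
in dimension $d\geq2$. The main example is the harmonic trap, which in the plane
is the Ginibre gas with arbitrary coupling $\Gamma$. We prove that, at every
temperature, the free energy differs from its bulk value by $O(N^{1-1/d})$, with
no logarithmic loss. At high fixed temperature we show that this order is
attained, and we compute the coefficient up to an error which vanishes with the
inverse temperature. For the Ginibre gas, the coefficient of $\sqrt N$ diverges
like $\Gamma^{-1/2}$ as $\Gamma\to0$. This disproves the conjectured surface
tension formula $\frac{4}{3\sqrt\pi}\log\frac\Gamma2$. The proof joins different
gases through a layer of mean field fluid, after deleting the particles that this
fluid could not screen.
\end{abstract}
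\maketitle

\section{Introduction}

A trapped Coulomb gas fills a droplet. Once the explicit electrostatic terms are
removed, its free energy is proportional to the volume of the droplet, and
physics predicts a first correction proportional to the surface. Away from the
exactly solvable case, this is delicate to justify. The interaction has long
range, and no decay of correlations is known at a general temperature. We show
that the correction is always at most of surface order when the background is
uniform. We also show that the formula conjectured for it in the plane is wrong.

This introduction describes the problem and then states the results. Section
\ref{se:facts} collects the tools, Section \ref{se:proofs} contains the proofs,
and Section \ref{se:hist} discusses the origin of the problem and of the
arguments.

\subsection{The surface term of the Ginibre gas}

For $\Gamma>0$, let
\[
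Z_N^{\mathrm{Gin}}=\int_{\mathbb{C}^N}\prod_{i<j}|z_i-z_j|^\Gamma\,
\e^{-\frac{\Gamma N}{2}\sum_i|z_i|^2}\dd z_1\cdots\dd z_N,
\]
where $\mathrm{d}z$ is the area measure. The case $\Gamma=2$ is the complex
Ginibre ensemble, and $\Gamma=4,6,\ldots$ give the squared norms of the Laughlin
wave functions. The predicted expansion, see \cite{JMP,TF,CFTW} and the books
\cite{BF,Slect}, is
\begin{equation}\label{eq:conj}
\log Z_N^{\mathrm{Gin}}=-\frac{3\Gamma}{8}N^2+\frac\Gamma4N\log N+B_\Gamma N
-\tau_\Gamma\sqrt N+O(\log N).
\end{equation}
The coefficient $\tau_\Gamma$ is called the surface tension. A conjecture
attributed to Lutsyshin, see \cite{CFTW,BF}, gives it the value
\begin{equation}\label{eq:luts}
\tau_\Gamma=\frac{4}{3\sqrt\pi}\log\frac\Gamma2 .
\end{equation}
The sign depends on whether one expands $\log Z$ or $-\log Z$, and plays no role
in our disproof.

For $\Gamma=2$ the expansion is known to high order, for many potentials
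\cite{BKS,BYY}. For general $\Gamma$ and general potentials, Lebl\'e and Serfaty
\cite{LS} obtained the terms up to order $N$. Bauerschmidt, Bourgade, Nikula and
Yau \cite{BBNY}, and then Serfaty \cite{S23} in all dimensions, gained a power of
$N$ in the remainder without reaching the surface order. The closest result to
ours is due to Armstrong and Serfaty \cite{AS}. For a uniform background in a
cube with Neumann boundary condition, they obtain the surface order up to a
power of $\log N$. Paving a curved droplet with cubes loses a further logarithm,
and any such loss hides the coefficient $\tau_\Gamma$.

\subsection{Model and main results}

Let $d\geq2$ and let $g$ be the Coulomb kernel, normalized by
$-\Delta g=\delta_0$. Thus $g=-\frac1{2\pi}\log|\cdot|$ if $d=2$, and $g$ is a
multiple of $|\cdot|^{2-d}$ otherwise. Fix a bounded open set $S\subset\R^d$ with
smooth boundary and unit volume. Fix also a continuous function
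$\zeta:\R^d\to[0,\infty)$, vanishing on $S$, such that for some $c,C>0$,
\begin{equation}\label{eq:zeta}
\zeta(x)\sim\tfrac12\dist(x,S)^2\ \text{ as }\dist(x,S)\to0^+,\qquad
\zeta\geq c\log(1+\dist(\cdot,S)^2),\qquad \Delta\zeta\leq C,
\end{equation}
the last inequality being in the sense of distributions. We set
\[
R=N^{1/d},\qquad\Lambda=RS,\qquad\zeta_N=R^2\zeta(\cdot/R).
\]
The energy of $N$ unit charges in a neutralizing background on $\Lambda$ is
\[
H=\sum_{i<j}g(x_i-x_j)-\sum_i(g*\one_\Lambda)(x_i)
+\frac12\int_\Lambda g*\one_\Lambda .
\]
The partition functions with a trap and with a hard wall are
\[
Z_N=\frac{\e^{-N}}{N!}\int_{(\R^d)^N}\e^{-\beta H-\beta\sum_i\zeta_N(x_i)}\dd x
\quad\text{and}\quad
Z_N^{\mathrm{wall}}=\frac{\e^{-N}}{N!}\int_{\Lambda^N}\e^{-\beta H}\dd x .
\]
The harmonic trap corresponds to a ball $S$ and to the radial $\zeta$ with
$\Delta\zeta=\one_{S^c}$. In the plane it is the Ginibre gas, with
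$\beta=2\pi\Gamma$. The planar jellium of Chafa\"i, Garc\'ia-Zelada and Jung
\cite{CGJ}, with background charge $\lambda N$ and $\lambda>1$, corresponds to a
disc $S$ and to $\Delta\zeta=\one_{\sqrt\lambda S\setminus S}$.

\begin{theorem}[Surface order: any temperature]\label{th:all}
For all $d\geq2$ and $\beta>0$, there is a real number $f(\beta)$, independent of
$S$ and $\zeta$, such that as $N\to\infty$,
\[
\log Z_N=-\beta f(\beta)N+O(N^{1-1/d})
\quad\text{and}\quad
\log Z_N^{\mathrm{wall}}=-\beta f(\beta)N+O(N^{1-1/d}).
\]
\end{theorem}

No assumption is made on the phase of the gas. The next result shows that the
exponent cannot be lowered in general. It involves the positive constant
\begin{equation}\label{eq:kappa}
\kappa=\int_0^\infty\Bigl(\sqrt{2(u-1+\e^{-u})}-\sqrt{2(u-1)_+}\Bigr)\dd u ,
\end{equation}
whose numerical value is about $0.77$. We write $|\partial\Lambda|$ for the
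surface area of $\partial\Lambda$.

\begin{theorem}[Surface tension: high temperature]\label{th:high}
There is a constant $C=C(d,S,\zeta)$ such that for all $0<\beta\leq1/2$,
\[
\varlimsup_{N\to\infty}
\Bigl|\frac{\log Z_N+\beta f(\beta)N}{|\partial\Lambda|}
-\frac{\kappa}{\sqrt\beta}\Bigr|\leq C\sqrt\beta\,(\log\beta)^2 .
\]
\end{theorem}

Both theorems are proved in Section \ref{se:main}. Note that $\beta$ stays fixed
while $N\to\infty$.

\begin{theorem}[Ginibre gas]\label{th:gin}
For every $\Gamma>0$ there is a real number $B_\Gamma$ such that the sequence
$\tau_{N,\Gamma}$ defined by
\[
\log Z_N^{\mathrm{Gin}}=-\frac{3\Gamma}{8}N^2+\frac\Gamma4N\log N+B_\Gamma N
-\tau_{N,\Gamma}\sqrt N
\]
is bounded. Moreover, as $\Gamma\to0$,
\[
\varlimsup_{N\to\infty}\bigl|\tau_{N,\Gamma}+\kappa\sqrt{2/\Gamma}\bigr|
=O\bigl(\sqrt\Gamma(\log\Gamma)^2\bigr).
\]
In particular, for every small enough $\Gamma$, the value \eqref{eq:luts} is not
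a limit point of $\tau_{N,\Gamma}$ or of $-\tau_{N,\Gamma}$.
\end{theorem}

Section \ref{se:gin} deduces this from the first two theorems.

In \cite{CGJ}, a trapped gas is read as a jellium, and
the Gibbs variational formula is applied after moving part of the potential into
the reference measure. When $\beta$ is of order $1/N$, this leads to a crossover
density which balances energy and entropy. We use a similar balance at fixed
$\beta$, but only in a layer along the boundary. In this layer the crossover
equation of \cite{CGJ} becomes $(\log p)''=p-1$, and it produces $\kappa$.

The bulk is not of mean field type, and we never compute its free energy. As in
the study of the Gumbel edge in \cite{CGJ}, we compare two gases whose
backgrounds agree on a large region. Here the second gas lives on a torus. We cut
a droplet out of the periodic gas, and conversely we graft the trapped gas into
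the torus. A layer of fluid absorbs the electric flux created by each cut. The
obstacle is that the density of this fluid must be nonnegative, whereas the flux
is unbounded. The main new step is to delete the particles sitting at a high
potential. This has a cost of surface order, and a maximum principle then gives
positivity everywhere, for a layer whose width does not depend on $N$.

Two questions are left aside. We do not prove that $\tau_{N,\Gamma}$ converges,
and we do not treat backgrounds of nonconstant density, since we use translation
invariance.

\section{Essential facts on energy and entropy}\label{se:facts}

The letters $C,c$ denote positive constants depending only on $d,S,\zeta$. We fix
$\beta>0$, and $N$ always exceeds a threshold which may depend on $\beta$. The
width of the layers and the size of the errors will be
\[
\ell=\bigl\lceil C_0(1+\beta^{-1/2})\log(2+1/\beta)\bigr\rceil
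\quad\text{and}\quad
\cR=\beta\ell(\log\ell)R^{d-1}.
\]
Here $C_0$ is a large constant, on which $C,c$ do not depend until the end of
Section \ref{se:main}. By choosing $C_0$, we make $\ell$ and $\beta\ell^2$ as
large as we wish, and we ensure that
\begin{equation}\label{eq:ell}
\e^{-c\beta\ell^2}\leq\e^{-c\sqrt\beta\ell}\leq(2+1/\beta)^{-2}\leq\beta
\end{equation}
for each of the finitely many constants $c$ met below. We write
$\T=(\R/L\mathbb{Z})^d$, where $L$ is a large integer. A finite configuration $X$
is identified with the measure $\sum_{x\in X}\delta_x$.

\subsection{Smeared charges}

Let $\sigma$ be a bounded, compactly supported function of zero integral, on
$\R^d$ or on $\T$. Its energy is $\cE(\sigma)=\frac12\int|\nabla h|^2$, where
$-\Delta h=\sigma$, with $h=g*\sigma$ on $\R^d$. Integration by parts and the
Cauchy--Schwarz inequality give
\begin{equation}\label{eq:thomson}
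\cE(\sigma)\leq\frac12\int|E|^2
\quad\text{for every compactly supported field $E$ with }\dive E=\sigma.
\end{equation}

Fix a smooth radial probability density $\theta$ with $\{\theta>0\}=B(0,1)$, and
set $\theta_x=\theta(\cdot-x)$. In Fourier variables, $\cE(\theta_x-\theta_y)$ is
bounded by a constant times the integral, or the Riemann sum, of
$|\widehat\theta(k)|^2\min(|x-y|^2,|k|^{-2})$. Hence, on $\R^d$ and on $\T$,
\begin{equation}\label{eq:dipole}
\cE(\theta_x-\theta_y)\leq C\log(2+|x-y|),
\quad\text{and}\quad\cE(\theta_x-\theta_y)\leq C\ \text{ if }d\geq3.
\end{equation}

Let $w=g-g*\theta*\theta$ and $\bar w=\int w$. By Newton's theorem, $w\geq0$,
$w=0$ outside $B(0,2)$, and $w\geq c$ on $B(0,1)$. Moreover $\widehat w\geq0$. If
$\sigma+q$ has zero integral and the supports of $\sigma$ and $q$ are at distance
at least $1$, then
\begin{equation}\label{eq:newton}
\cE(\sigma+\theta*q)=\cE(\sigma+q)-\frac12\int q\,(w*q)\leq\cE(\sigma+q).
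\end{equation}
Indeed, replacing $q$ by $\theta*q$ subtracts $(g-g*\theta)*q$ from the
potential, and this function vanishes on the support of $\sigma$.

We define
\[
W(X)=\sum_{i<j}w(x_i-x_j)
\quad\text{and}\quad
\tH(X)=\cE(\theta*(X-\one_\Lambda))+W(X)\geq0 .
\]
With $e_1=\frac12((g*\theta*\theta)(0)+\bar w)$, expanding the energy gives
\[
H+e_1N=\tH+\int w*\one_{\Lambda^c}\dd X-\frac12\int_\Lambda w*\one_{\Lambda^c}.
\]
Therefore
\begin{equation}\label{eq:HH}
\tH-CR^{d-1}\leq H+e_1N\leq\tH+\bar w\,X(\{\dist(\cdot,\Lambda^c)\leq2\}).
\end{equation}
In particular $Z_N<\infty$ for large $N$. Let $\tZ_N$ be defined as $Z_N$ with
$\tH$ in place of $H$, and let $P^{\mathrm{trap}}$ be the corresponding Gibbs law
of $X$.

To a configuration $X$ and a field $E$ we attach the energy measure
\[
\fe=\frac12|E|^2\dd x+\frac12\sum_{x\in X}\omega_X(x)\delta_x,
\qquad\text{where}\quad\omega_X(x)=\sum_{y\in X\setminus\{x\}}w(x-y).
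\]

\subsection{Entropy and the periodic jellium}

Let $\Pi_B$ be the law of the Poisson process of unit intensity on $B$. For a law
$P$ on configurations, $P_B$ denotes the law of $X\cap B$. We write
$D(\cdot\mid\cdot)$ for the relative entropy, which decreases under restriction.
The Gibbs variational formula states that, for a probability measure $\Pi$ and a
function $\Phi$ bounded below,
\begin{equation}\label{eq:gibbs}
-\log\E_\Pi\e^{-\Phi}=\min_P\{D(P\mid\Pi)+\E_P\Phi\},
\end{equation}
and that the minimum is attained at the Gibbs law.

\begin{lemma}[Sampling a fluid]\label{le:sample}
Let $\rho\geq0$ be bounded and carried by the union $V$ of finitely many disjoint
bounded sets $V_j$. Suppose that the masses $M_j=\int_{V_j}\rho$ are positive
integers, with sum $M$. Let $Y$ consist of independent points, $M_j$ of which
have density $\rho\one_{V_j}/M_j$ for each $j$. Then, for every symmetric $\Phi$
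bounded below,
\[
-\log\frac1{M!}\int_{V^M}\e^{-\Phi}
\leq\E\Phi(Y)+\int(\rho\log\rho-\rho)+\sum_j(1+\log M_j).
\]
Moreover $\E W(Y)\leq\frac{\bar w}2\int\rho^2$ and
$\E\,\cE(\theta*(Y-\rho))\leq C\sum_jM_j\log(2+\diam V_j)$. If $d\geq3$, the last
bound can be replaced by $CM$.
\end{lemma}

\begin{proof}
Restrict the integral to the configurations with $M_j$ points in each $V_j$,
which replaces $M!$ by $\prod_jM_j!$. Then use Jensen's inequality and
$\log m!\leq m\log m-m+1+\log m$. By independence,
$\E W(Y)\leq\frac12\int\rho\,(w*\rho)$. Finally, $Y-\rho$ is a sum of $M$
independent centered terms, and \eqref{eq:dipole} bounds the mean energy of each.
\end{proof}

For $L^d$ points on $\T$, set $\tH(X)=\cE(\theta*X-1)+W(X)$, and let
$P^{\mathrm{per}}$ be the Gibbs law at inverse temperature $\beta$. Its free
energy per unit volume is
\[
\ff_L=-L^{-d}\log\E_{\Pi_\T}\bigl[\one_{X(\T)=L^d}\,\e^{-\beta\tH(X)}\bigr]\geq0.
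\]
We equip $X$ with the gradient field $E$ such that $\dive E=\theta*X-1$, so that
$\fe(\T)=\tH(X)$. Let $B^\square$ be the union of the unit lattice cubes meeting
a set $B$.

\begin{lemma}[Local free energy]\label{le:per}
If $L\geq\ell$, then $\ff_L\leq C\beta\log\ell$. For every Borel set
$B\subset\T$, we have under $P^{\mathrm{per}}$
\[
\beta\,\E\fe(B)\leq\ff_L|B|
\quad\text{and}\quad
D(P^{\mathrm{per}}_B\mid\Pi_B)+\beta\,\E\fe(B)\leq\ff_L|B^\square|.
\]
\end{lemma}

\begin{proof}
For the first bound, apply Lemma \ref{le:sample} with $\rho=1$ and with boxes
$V_j$ whose sides are integers in $[\ell,2\ell]$, and use $\ell^{-2}\leq\beta$.

By \eqref{eq:gibbs}, $\ff_LL^d=D(P^{\mathrm{per}}\mid\Pi_\T)+\beta\E\fe(\T)$. By
translation invariance, $\E\fe$ is a multiple of the Lebesgue measure. It remains
to see that a union $I$ of unit cubes satisfies
\[
D(P^{\mathrm{per}}_I\mid\Pi_I)\leq|I|L^{-d}D(P^{\mathrm{per}}\mid\Pi_\T).
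\]
Order all the cubes, and let $h_i$ be the conditional relative entropy of the
$i$-th cube given the previous ones. By the chain rule, $\sum_ih_i$ is the total
relative entropy. By the chain rule and convexity,
$D(P^{\mathrm{per}}_I\mid\Pi_I)\leq\sum_{i\in I}h_i$. Averaging over the integer
translates of $I$ gives the claim.
\end{proof}

We call \emph{cells} the cubes of the grid of mesh $1/d$. Their diameter is less
than $1$.

\begin{lemma}[Overcrowding]\label{le:crowd}
Under $P^{\mathrm{per}}$ and under $P^{\mathrm{trap}}$, every cell $K$ satisfies
\[
\beta\,\E\bigl[X(K)^2\one_{X(K)\geq t}\bigr]\leq C(1+1/\beta)\e^{-c\beta t}
\quad\text{for all }t\geq C.
\]
\end{lemma}

\begin{proof}
Given the other particles $X'$, a particle has a density proportional to
$\e^{-\beta h}$, where $-\Delta h\geq X'-C$. In the trap this uses
$\Delta\zeta\leq C$. Since $-\Delta w=\delta_0-\theta*\theta$, we have almost
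everywhere
\[
h-\theta*\theta*h=w*(-\Delta h)\geq w*X'-C.
\]
Jensen's inequality gives
$\e^{\beta w*X'}\e^{-\beta h}\leq\e^{C\beta}\,\theta*\theta*\e^{-\beta h}$. We
integrate over $K$ and sum over the particles. As $\omega_X\geq c(X(K)-1)$ on
$X\cap K$, we obtain
\[
\E\bigl[X(K)\e^{c\beta X(K)}\bigr]\leq C\e^{C\beta}m,
\qquad\text{where}\quad m=\sup_K\E X(K)<\infty .
\]
By convexity, $m\e^{c\beta m}\leq C\e^{C\beta}m$, so $m\leq C(1+1/\beta)$. We
conclude with $\beta n\one_{n\geq t}\leq C\e^{-c\beta t/2}\e^{c\beta n}$, the
factor $\e^{C\beta}$ being absorbed when $t$ is large.
\end{proof}

\subsection{The crossover profile}

\begin{lemma}[Trial profiles]\label{le:profile}
Let $T=\sqrt\beta\ell$.
\begin{enumerate}
\item There is a $C^{1,1}$ function $v_*:\R\to[0,1]$, equal to $0$ on
$(-\infty,-T]$ and to $1$ on $[T,\infty)$, such that $|v_*'|+|v_*''|\leq C$ and
\[
\int\Bigl(\e^{-v_*-t_+^2/2}+(v_*-1)\one_{t<0}+\tfrac12v_*'^2\Bigr)\dd t
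\leq\kappa+C\beta .
\]
\item There is a Lipschitz function $\xi$, supported in $[-T,T]$, such that
$p_*=\one_{t<0}+\xi'$ satisfies $c\one_{t<0}\leq p_*\leq C$ and
\[
\int\Bigl(p_*\log p_*+\tfrac12t_+^2p_*+\tfrac12\xi^2\Bigr)\dd t
\leq-\kappa+C\beta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The equation $u'=\sqrt{2(u-1+\e^{-u})}$ has an increasing solution
$u:\R\to(0,\infty)$, unique up to translation. With $p=\e^{-u}$, we have
$u''=1-p$. The function $u$ decays exponentially at $-\infty$, and $p$ has
Gaussian decay at $+\infty$. Fix the translation by requiring $u'(t)-t\to0$ at
$+\infty$, and set $v=u-t_+^2/2$. Then
\[
-v''=p-\one_{t<0},\qquad v'>0,\qquad\int(p-\one_{t<0})=0.
\]
For $t>0$ we have $v'=\int_t^\infty p$ and $v-1=tv'+\frac12v'^2-p$. Thus
$v-\one_{t>0}$, $v'$ and $v''$ are $O(\e^{-c|t|})$.

Change variables in \eqref{eq:kappa}, and use $u'^2=\frac12u'^2+u-1+p$. This
gives
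\[
\kappa=\lim_{r\to\infty}\Bigl(\int_{-\infty}^ru'^2-\frac{r^3}3\Bigr)
=\lim_{r\to\infty}\Bigl(\int_{-\infty}^r\bigl(\tfrac12u'^2+u\bigr)-r-\frac{r^3}3\Bigr)
=\int_{-\infty}^0v+\frac12\int v'^2,
\]
where the last step uses $\frac12u'^2+u=\frac12v'^2+(tv)'+t^2$ for $t>0$. Hence
the integral in (1) equals $\kappa$ for the function $v$. For $\xi=-v'$, the
integral in (2) is $\int(-pv+\frac12v'^2)$. It equals $-\kappa$ because
$\int(p-\one_{t<0})v=\int v'^2$.

Let $\chi$ be a smooth even cutoff, nonincreasing on $[0,\infty)$, equal to $1$
on $[0,T-1]$ and to $0$ on $[T,\infty)$, with $|\chi'|+|\chi''|\leq C$. Take
$v_*=\one_{t>0}+\chi(v-\one_{t>0})$ and $\xi=-\chi v'$. For $t>0$ we have
$p_*=\chi p-\chi'v'\geq0$. For $t<0$ we have $p_*\geq p(0)-C\e^{-cT}\geq c$. The
cutoff changes both integrals by $O(\e^{-cT})$, which is $O(\beta)$ by
\eqref{eq:ell}.
\end{proof}

\section{Proofs}\label{se:proofs}

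\subsection{A jellium with a fluid layer}

Fix $\delta>0$ such that the signed distance to $\partial S$, negative in $S$, is
smooth up to distance $3\delta$. By truncating the signed distance to
$\partial\Lambda$, we get a smooth $1$-Lipschitz function $s$ on $\R^d$ with
$|s|\leq CR$ and $|\nabla^2s|\leq C/R$. We take it equal to the signed distance
up to distance $\delta R$, of modulus at least $\delta R$ elsewhere, and locally
constant beyond distance $2\delta R$. In the normal coordinates $x=y+s\,\nu(y)$,
$y\in\partial\Lambda$, we have
\begin{equation}\label{eq:normal}
\mathrm{d}x=J\dd y\dd s,\qquad J=1+O(|s|/R),\qquad
\dive(F\nu)=J^{-1}\partial_s(JF).
\end{equation}
Fix an integer $L_0$ such that $S+B(0,4\delta)\subset(-L_0/2,L_0/2)^d$, and let
\begin{equation}\label{eq:L}
L_0R\leq L\leq4L_0R .
\end{equation}
Then $\Lambda$ and $s$ can also be viewed on $\T$. Given $a\in[-\sqrt R,0]$, set
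\begin{gather*}
\Omega_-=\{s\leq a\},\qquad A=\{a<s<a+\ell+6\},\qquad
\Omega_+=\{s\geq a+\ell+6\}\subset\T,\\
A'=\{a+3<s<a+\ell+3\}.
\end{gather*}
We use two geometries, in both of which $U=\Omega\cup A$:
\begin{itemize}
\item \emph{open}: $a=-2\ell-6$, $\Omega=\Omega_-$, and $U=\{s<-\ell\}\subset\R^d$;
\item \emph{periodic}: $a$ is arbitrary, $\Omega=\Omega_-\cup\Omega_+$, and $U=\T$.
\end{itemize}
The particles will live in $\Omega$, and the screening fluid in $A'$.

Every component of $U$ meets $A'$, so
\[
\|\eta\|^2=\int_U|\nabla\eta|^2+\ell^{-2}\int_{A'}\eta^2
\]
defines a Hilbert norm on $H^1(U)$. Let $\|\cdot\|_*$ be the dual norm. For
$X\subset\Omega$, let $\sigma_X=\theta*(X-\one_\Omega)$, let $\varphi_X$ be its
Riesz representative, and let $q_X=-\ell^{-2}\varphi_X\one_{A'}$. Then, on $\R^d$
or on $\T$,
\begin{equation}\label{eq:Q}
\dive(-\one_U\nabla\varphi_X)=\sigma_X+q_X,\qquad
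Q(X):=\frac12\|\sigma_X\|_*^2
=\frac12\int_U|\nabla\varphi_X|^2+\frac{\ell^2}2\int q_X^2 .
\end{equation}
By elliptic regularity, $\varphi_X$ is $C^1$ in $U$.

We introduce the barrier
\[
b=\tfrac12\ell^2+c_0\dist\bigl(s,[a-1,a+\ell+7]\bigr)^2 .
\]
Where the second term is nonzero, $\theta*\one_\Omega=1$. Hence, for a small
constant $c_0>0$, we have on $U$
\begin{equation}\label{eq:b}
|\Delta b|\leq\theta*\one_\Omega
\quad\text{and}\quad b\geq c(\ell^2+\dist(\cdot,A)^2).
\end{equation}
At most $C(\ell+t)R^{d-1}$ cells meet $U$ and lie within distance $t$ of $A$.
Together with \eqref{eq:ell}, this gives
\begin{equation}\label{eq:sum}
(1+1/\beta)\sum_{K\cap U\neq\varnothing}\e^{-c\beta(\ell^2+\dist(K,A)^2)}
\leq C\beta\ell R^{d-1}\leq C\cR .
\end{equation}

Let $n_X(x)=X(B(x,4))$, and let $\Omega^\partial$ be the set of points of
$\Omega$ within distance $2$ of $A$. With a constant $C_1$ chosen in Step 1
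below, we define
\[
\Pen(X)=\sum_{x\in X}\bigl(C_1n_X(x)-\tfrac14b(x)\bigr)_+,\qquad
\cH(X)=Q(X)+W(X)+\bar wX(\Omega^\partial)+\Pen(X),
\]
and
\[
\cY=\E_{\Pi_\Omega}\e^{-\beta\cH(X)} .
\]
The theorems follow from two comparisons between $\cY$ and true gases.

\begin{lemma}[From fluid to particles]\label{le:fill}
In the periodic geometry, $\ff_LL^d\leq-\log\cY+C\cR$. In the open geometry,
\begin{align*}
\beta e_1N-\log Z_N^{\mathrm{wall}}&\leq-\log\cY+C\cR,\\
\beta e_1N-\log Z_N&\leq-\log\cY-\kappa\beta^{-1/2}|\partial\Lambda|+C\cR .
\end{align*}
\end{lemma}

Let $\Sigma_-=\{|s-a|\leq3\}$ and $\Sigma_+=\{|s-a-\ell-6|\leq3\}$. In the next
statement, only the sign $-$ occurs in the open geometry.

\begin{lemma}[From particles to fluid]\label{le:cut}
Let $X_-$ have law $P^-\in\{P^{\mathrm{per}},P^{\mathrm{trap}}\}$, and let $X_+$
have law $P^+=P^{\mathrm{per}}$. Let $E_\pm$ be square integrable fields,
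functions of $X_\pm$, with $\dive E_\pm=\theta*X_\pm-1$ in the interior of
$\Omega_\pm$. Let $\fe_\pm$ be the energy measures. Then
\[
-\log\cY\leq\sum_\pm\Bigl(D(P^\pm_{\Omega_\pm}\mid\Pi_{\Omega_\pm})
+\beta\,\E\fe_\pm(\Omega_\pm)+C\beta\ell\,\E\fe_\pm(\Sigma_\pm)\Bigr)+C\cR .
\]
\end{lemma}

All these bounds are uniform in $a$ and $L$.

\subsection{Proof of Lemma \ref{le:fill}}

We say that $X\subset\Omega$ is \emph{stable} if
\begin{equation}\label{eq:stable}
(\theta*\varphi_X)(x)+C_1n_X(x)\leq b(x)\quad\text{for all }x\in X.
\end{equation}

\begin{proof}[Proof of Lemma \ref{le:fill}]
\emph{Step 1: if $X$ is stable, then $q_X\geq-1/2$.} Let $m$ be the maximum of
$(\varphi_X-b)_+$ on the support of $\theta*X$, with $m=0$ if $X$ is empty. The
function $\eta=(\varphi_X-b-m)_+$ vanishes on this support, and
$\eta^2\leq\varphi_X\eta$. Since $\nabla b$ has compact support in $U$, the
definition of $\varphi_X$ and \eqref{eq:b} give
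\[
\|\eta\|^2\leq\int_U\nabla(\varphi_X-b)\cdot\nabla\eta
+\ell^{-2}\int_{A'}\varphi_X\eta
=\int_U\eta\,(\theta*X-\theta*\one_\Omega+\Delta b)\leq0 .
\]
Thus $h=m+b-\varphi_X$ is nonnegative on $U$.

Suppose that $m>0$. Then $h$ vanishes somewhere in $\overline{B(x,1)}$, for some
$x\in X$. The ball $B(x,3)$ lies in $U\setminus A'$, and on it
$|\Delta h|=|\sigma_X+\Delta b|\leq Cn_X(x)$. On this ball, $h$ is therefore
within $Cn_X(x)$ of a nonnegative harmonic function. Harnack's inequality yields
$h\leq Cn_X(x)$ on $B(x,1)$. Since $(\theta*b)(x)\geq b(x)-C$, we get
\[
(\theta*\varphi_X)(x)\geq b(x)+m-C_1n_X(x)
\]
for a constant $C_1$ depending only on $d$ and $\theta$. This is our choice of
$C_1$, and the inequality contradicts \eqref{eq:stable}. Hence $m=0$, and
$\varphi_X\leq b=\ell^2/2$ on $A'$.

\medskip

\emph{Step 2: reduction to stable configurations.} We first show that
\begin{equation}\label{eq:self}
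\|\theta_x\|_*^2\leq C(\ell+\dist(x,A))\leq\tfrac12b(x),\qquad x\in\Omega .
\end{equation}
If the unit balls centered on a segment $[x,y]$ lie in $U$, the Cauchy--Schwarz
inequality gives
\[
|(\theta*\eta)(x)-(\theta*\eta)(y)|^2\leq C|x-y|\int_U|\nabla\eta|^2 .
\]
Use this from $x$ to a nearest point $y$ of the surface $\{s=a+3+\ell/2\}$, and
then from $y$ to each point of $B(y,\ell/4)$. The mean of $|\theta*\eta|^2$ on
this ball is at most $C\ell^{-d}\int_{A'}\eta^2\leq C\|\eta\|^2$. This proves the
first inequality in \eqref{eq:self}. The second follows from \eqref{eq:b}, since
$\ell$ is large.

Suppose now that $x\in X$ violates \eqref{eq:stable}. We have
\[
Q(X)-Q(X\setminus\{x\})=(\theta*\varphi_X)(x)-\tfrac12\|\theta_x\|_*^2
\geq(\theta*\varphi_X)(x)-\tfrac14b(x).
\]
Deleting $x$ lowers $\Pen$ by at least $C_1n_X(x)-b(x)/4$, and does not increase
the two remaining terms of $\cH$. It therefore lowers $\cH$ by at least $b(x)/2$.
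Successive deletions end at a stable configuration, possibly empty, so that
\[
\e^{-\beta\cH(X)}\leq\sum_{X'\subset X,\ X'\text{ stable}}\e^{-\beta\cH(X')}
\prod_{x\in X\setminus X'}\e^{-\beta b(x)/2}.
\]
Integrating against $\Pi_\Omega$, and using \eqref{eq:b} and \eqref{eq:sum}, we
find
\begin{equation}\label{eq:delete}
\cY\leq\exp\Bigl(\int_\Omega\e^{-\beta b/2}\Bigr)
\E_{\Pi_\Omega}\bigl[\one_{\mathrm{stable}}\,\e^{-\beta\cH}\bigr]
\leq\e^{C\cR}\,\E_{\Pi_\Omega}\bigl[\one_{\mathrm{stable}}\,\e^{-\beta\cH}\bigr].
\end{equation}

\medskip

\emph{Step 3: choice of the fluid.} We treat the three inequalities together,
with the following data.
\begin{itemize}
\item For the torus: $N_*=L^d$, $\mu=1$, $E_0=0$, and $\Phi=\beta\tH$.
\item For the wall: $N_*=N$, $\mu=\one_\Lambda$, $E_0=0$, and
$\Phi=\beta(H+e_1N)$.
\item For the trap: $N_*=N$, $\Phi=\beta(H+e_1N+\sum_i\zeta_N(x_i))$, and
\[
E_0=\beta^{-1/2}\xi(\sqrt\beta s)J^{-1}\nu,\qquad
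\mu=\one_\Lambda+\dive E_0=\one_\Lambda+J^{-1}\xi'(\sqrt\beta s).
\]
\end{itemize}
By Lemma \ref{le:profile} and \eqref{eq:normal}, in each case $0\leq\mu\leq C$
and $\int\mu=N_*$. On $U$ we have $\mu=1$ and $E_0=0$. Set $\cM=0$ in the first
two cases. For the trap, set
\[
\cM=\int\mu\log\mu+\beta\int\zeta_N\mu+\frac\beta2\int|E_0|^2 .
\]
On $\{|s|\leq\ell\}$, we have $J\to1$ and $\zeta_N-s_+^2/2\to0$ uniformly as
$N\to\infty$. Hence $\sqrt\beta\cM/|\partial\Lambda|$ tends to the integral in
Lemma \ref{le:profile}(2). Since $\sqrt\beta\leq\beta\ell$, we get for the trap
\begin{equation}\label{eq:primal}
\cM\leq-\kappa\beta^{-1/2}|\partial\Lambda|+C\cR .
\end{equation}

Fix a stable $X$, write $q=q_X$, and let $\rho=\mu\one_{\Omega^c}+q$. By Step 1,
$\rho\geq0$ everywhere and $\rho\geq1/2$ on $A$. By \eqref{eq:Q},
$\int q=|\Omega|-X(\Omega)$, so the mass of $\rho$ is the integer
$M=N_*-X(\Omega)$. Since $\rho$ is carried by a layer of width at most $C\ell$,
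\begin{equation}\label{eq:mass}
M+\int\rho^2\leq C\ell R^{d-1}+C\int q^2 .
\end{equation}

We sample $Y$ from $\rho$ as in Lemma \ref{le:sample}. If $d\geq3$, we use a
single piece. If $d=2$, we run along the curves of $\partial\Lambda$ one after
the other, and cut the layer along normals into pieces of mass $\ell^2$, the last
one being possibly lighter. As $\rho\geq1/2$ on $A$, the pieces have diameter at
most $C\ell$, except for at most $C$ of them which are shared between curves.
These contribute at most $C\beta\ell^2\log R\leq\cR$ to the next bound. In all
dimensions,
\begin{equation}\label{eq:noise}
\sum_j(1+\log M_j)+\beta\,\E\,\cE(\theta*(Y-\rho))\leq C\beta M\log\ell+C\cR .
\end{equation}

\medskip

\emph{Step 4: cost of the added particles.} The mean smeared charge of $X\cup Y$,
background included, is $\sigma_X+\theta*(q+\dive E_0)$. The support of
$q+\dive E_0$ is at distance at least $3$ from $\Omega$. By \eqref{eq:newton},
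\eqref{eq:thomson} and \eqref{eq:Q}, this mean charge has energy at most
$\frac12\int_U|\nabla\varphi_X|^2+\frac12\int|E_0|^2$. Also $\rho\leq1$ within
distance $2$ of $\Omega$, so $\int w*\rho\dd X\leq\bar wX(\Omega^\partial)$. It
follows that
\[
\E\tH(X\cup Y)\leq\frac12\int_U|\nabla\varphi_X|^2+\frac12\int|E_0|^2
+\E\,\cE(\theta*(Y-\rho))+W(X)+\bar wX(\Omega^\partial)+\frac{\bar w}2\int\rho^2 .
\]
In the open geometry, the last term of \eqref{eq:HH} involves only $Y$, and is at
most $\bar wM$. For the entropy we have
\[
\int(\rho\log\rho-\rho)+N_*-|\Omega|
=\int\mu\log\mu+\int_{A'}\bigl((1+q)\log(1+q)-q\bigr)
\leq\int\mu\log\mu+\int q^2 .
\]
Let $V=\{\rho>0\}\subset\Omega^c$, and define
\[
I(X)=\frac{\e^{-(N_*-|\Omega|)}}{M!}\int_{V^M}\e^{-\Phi(X\cup Y)}\dd Y .
\]
Lemma \ref{le:sample}, \eqref{eq:mass} and \eqref{eq:noise} now give
\begin{multline*}
-\log I(X)\leq
\beta\Bigl(\frac12\int_U|\nabla\varphi_X|^2+W(X)+\bar wX(\Omega^\partial)\Bigr)
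+(1+C\beta\log\ell)\int q^2+\cM+C\cR\\
\leq\beta\cH(X)+\cM+C\cR ,
\end{multline*}
because $1+C\beta\log\ell\leq\beta\ell^2/2$. Splitting a configuration into its
parts in $\Omega$ and in $\Omega^c$, we see that
\[
\frac{\e^{-N_*}}{N_*!}\int\e^{-\Phi}\geq
\E_{\Pi_\Omega}\bigl[\one_{\mathrm{stable}}\,I(X)\bigr].
\]
The lemma follows from \eqref{eq:delete} and \eqref{eq:primal}.
\end{proof}

\subsection{Proof of Lemma \ref{le:cut}}

\begin{proof}[Proof of Lemma \ref{le:cut}]
Take $X_-$ and $X_+$ independent, and let $X$ be the union of the sets
$X_\pm\cap\Omega_\pm$. We use the law of $X$ in \eqref{eq:gibbs}. Its relative
entropy is the sum of those in the statement, so we have to bound $\E\cH(X)$.

\emph{The field.} Let $\chi$ be a smooth function of $s$ with values in $[0,1]$
and $|\nabla\chi|\leq C$, equal to $1$ for $s\leq a-1$ and to $0$ for
$s\geq a-1/2$. The function
\[
r=\dive(\chi E_-)-\theta*\bigl((X_-\cap\Omega_-)-\one_{\Omega_-}\bigr)
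\]
is supported in $\{|s-a|\leq1\}$, and $|r|\leq C(|E_-|+\theta*X_-+1)$. We move
this charge into $A'$ along the normals, by setting
\[
q_-(y,s)=\frac{\one_{A'}}{\ell J}\int(rJ)(y,t)\dd t
\quad\text{and}\quad
G(y,s)=\frac{\nu(y)}{J}\int_{t<s}\bigl((q_--r)J\bigr)(y,t)\dd t .
\]
The field $G$ is supported in $\{a-1\leq s\leq a+\ell+3\}$, and $\dive G=q_--r$
by \eqref{eq:normal}. The Cauchy--Schwarz inequality gives
\[
\int|G|^2+\ell^2\int q_-^2\leq C\ell\int r^2 .
\]
Every cell satisfies $X_-(K)^2\leq1+C\fe_-(K)$, because $w\geq c$ on $B(0,1)$.
Summing over the cells which meet $\{|s-a|\leq2\}$, we get
\[
\int r^2+X_-(\Omega_-\cap\Omega^\partial)\leq C\fe_-(\Sigma_-)+CR^{d-1}.
\]

In the periodic geometry, make the symmetric construction for $\Omega_+$. Let
$E'$ be the sum of the fields $\chi E_\pm+G$, and let $q'$ be the sum of the
$q_\pm$. Then $E'$ has compact support in $U$, $q'$ is carried by $A'$, and
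$\dive E'=\sigma_X+q'$. By the definition of the dual norm,
\[
Q(X)\leq\frac12\int|E'|^2+\frac{\ell^2}2\int q'^2 .
\]
We have $E'=E_\pm$ on $\Omega_\pm\setminus\Sigma_\pm$, and the two parts of $X$
do not interact through $w$. Therefore
\[
\cH(X)-\Pen(X)\leq\sum_\pm\bigl(\fe_\pm(\Omega_\pm)+C\ell\,\fe_\pm(\Sigma_\pm)\bigr)
+C\ell R^{d-1}.
\]

\emph{The penalty.} Assign to each $x\in X$ a most populated cell $K$ among those
meeting $B(x,4)$. Then $n_X(x)\leq CX(K)$, and at most $CX(K)$ points are
assigned to a given $K$. By \eqref{eq:b},
\[
\Pen(X)\leq C\sum_KX(K)^2\one_{X(K)\geq c(\ell^2+\dist(K,A)^2)} .
\]
No cell meets both $\Omega_-$ and $\Omega_+$. Lemma \ref{le:crowd} and
\eqref{eq:sum} thus give $\beta\,\E\Pen(X)\leq C\cR$.
\end{proof}

\subsection{Proof of Theorems \ref{th:all} and \ref{th:high}}\label{se:main}

\begin{proof}[Proof of Theorems \ref{th:all} and \ref{th:high}]
\emph{Cutting a droplet out of the torus.} In the open geometry, apply Lemma
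\ref{le:cut} with $P^-=P^{\mathrm{per}}$. Since $\Omega_-^\square\subset\Lambda$
and $|\Sigma_-|\leq CR^{d-1}$, Lemma \ref{le:per} gives
$-\log\cY\leq\ff_LN+C\cR$. By Lemma \ref{le:fill},
\begin{align}
\log Z_N^{\mathrm{wall}}&\geq(\beta e_1-\ff_L)N-C\cR,\label{eq:lowwall}\\
\log Z_N&\geq(\beta e_1-\ff_L)N+\kappa\beta^{-1/2}|\partial\Lambda|-C\cR .
\label{eq:low}
\end{align}

\medskip

\emph{Changing the reference measure.} Let $\psi=\beta^{-1}v_*(\sqrt\beta s)$.
For a configuration $X$ of $N$ points in $\R^d$, let $\fe$ be the energy measure
associated with the field
\[
E=-\nabla g*\theta*(X-\one_\Lambda)+\nabla\psi .
\]
We have $\dive E=\theta*X-1$ on $\{s<-\ell\}$. The function $\psi$ is constant
near infinity and the system is neutral, so expanding the square gives
\[
\tH(X)=\fe(\R^d)+\int\theta*\psi\dd X-\int_\Lambda\theta*\psi
-\frac12\int|\nabla\psi|^2 .
\]
Let $\Pi'$ be the Poisson law of intensity
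$\lambda=\e^{-\beta(\zeta_N+\theta*\psi)}$, which equals $1$ on
$\{s\leq-\ell-1\}$. Then
\[
\tZ_N=\e^{\cM'}\E_{\Pi'}\bigl[\one_{X(\R^d)=N}\,\e^{-\beta\fe(\R^d)}\bigr],
\qquad
\cM'=\int\lambda-N+\beta\int_\Lambda\theta*\psi+\frac\beta2\int|\nabla\psi|^2 .
\]
By \eqref{eq:gibbs}, with the expectation taken under $P^{\mathrm{trap}}$,
\begin{equation}\label{eq:F}
F:=\cM'-\log\tZ_N=D(P^{\mathrm{trap}}\mid\Pi')+\beta\,\E\fe(\R^d).
\end{equation}

We have $\psi\geq0$ and $|\nabla^2\psi|\leq C$, so
$|\theta*\psi-\psi|\leq C\one_{|s|\leq\ell+1}$. Replacing $\theta*\psi$ by $\psi$
thus changes $\cM'$ by at most $C\beta\ell R^{d-1}$. After this replacement,
$\sqrt\beta\cM'/|\partial\Lambda|$ tends to the integral in Lemma
\ref{le:profile}(1). Indeed, by \eqref{eq:zeta}, dominated convergence applies on
$\{|s|<\delta R\}$, where $\zeta_N\geq cs_+^2$, and the integral of
$\e^{-\beta\zeta_N}$ over $\{s\geq\delta R\}$ tends to zero. Hence
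$\cM'\leq\kappa\beta^{-1/2}|\partial\Lambda|+C\cR$, and by \eqref{eq:HH},
\begin{equation}\label{eq:FZ}
F\leq\beta e_1N-\log Z_N+\kappa\beta^{-1/2}|\partial\Lambda|+C\cR .
\end{equation}
In particular $F=O(N)$ for fixed $\beta$, by \eqref{eq:low}.

\medskip

\emph{Grafting the droplet into the torus.} We claim that
\begin{equation}\label{eq:graft}
\ff_LN\leq F+C\cR .
\end{equation}
Set $a_j=-\ell-4-7j$ and $y_j=\beta\,\E\fe(\{s>a_j+3\})\in[0,F]$. For
$0\leq j\leq\sqrt R/8$, consider the periodic geometry with $a=a_j$. Apply Lemma
\ref{le:cut} with the trapped gas and the field $E$ on $\Omega_-$, and with the
periodic gas on $\Omega_+$. By \eqref{eq:F}, the term with sign $-$ is at most
\[
F-y_j+C\ell(y_{j+1}-y_j).
\]
We have $|\Omega_+^\square|\leq L^d-N+C(\ell+j)R^{d-1}$. By Lemma \ref{le:per},
the term with sign $+$ is at most
\[
\ff_L(L^d-N)+C\cR(1+j/\ell).
\]
When we combine these bounds with Lemma \ref{le:fill}, the terms $\ff_LL^d$
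cancel. For some constant $C_2$, we are left with
\[
\ff_LN-F\leq C_2\ell(y_{j+1}-y_j)-y_j+C_2\cR(1+j/\ell).
\]
In terms of $z_j=y_j-C_2\cR j/\ell+\cR$, this reads
\[
\ff_LN-F-(C_2^2+C_2+1)\cR\leq C_2\ell(z_{j+1}-z_j)-z_j .
\]
If the left side were positive, we would get
$F+\cR\geq z_j\geq\cR(1+\frac1{C_2\ell})^j$ for all $j\leq\sqrt R/8$. This is
impossible for large $N$, since $F=O(N)$ and $\ell$ does not depend on $N$. This
proves \eqref{eq:graft}.

\medskip

\emph{Conclusion.} By \eqref{eq:low}, \eqref{eq:FZ} and \eqref{eq:graft}, for
large $N$ and every integer $L$ satisfying \eqref{eq:L},
\begin{equation}\label{eq:final}
\bigl|\log Z_N+(\ff_L-\beta e_1)N-\kappa\beta^{-1/2}|\partial\Lambda|\bigr|
\leq C\cR .
\end{equation}
Given large integers $L\leq L'\leq2L$, use this twice with
$R=\lfloor L/L_0\rfloor$. We obtain $|\ff_L-\ff_{L'}|\leq C\beta\ell(\log\ell)/L$.
Summing over dyadic scales shows that $\ff_L$ has a limit $\ff$, and that
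$|\ff_L-\ff|\leq C\beta\ell(\log\ell)/L$. We may therefore replace $\ff_L$ by
$\ff$ in \eqref{eq:lowwall} and \eqref{eq:final}.

Set $f(\beta)=\ff/\beta-e_1$, which involves neither $S$ nor $\zeta$. Then
\eqref{eq:final} gives Theorem \ref{th:all} for $Z_N$. It also gives Theorem
\ref{th:high}, because $\beta\ell\log\ell\leq C\sqrt\beta(\log\beta)^2$ for
$\beta\leq1/2$, now that $C_0$ is fixed. The statement for the wall follows from
\eqref{eq:lowwall} and $Z_N^{\mathrm{wall}}\leq Z_N$. Note that every $S$ admits
a function satisfying \eqref{eq:zeta}, namely $\frac12s_+^2+(|x|-r_0)_+^2$, with
$s$ taken at $R=1$ and $r_0$ large.
\end{proof}

\subsection{Proof of Theorem \ref{th:gin}}\label{se:gin}

\begin{proof}[Proof of Theorem \ref{th:gin}]
Take the planar harmonic trap with $\beta=2\pi\Gamma$. Then $\Lambda$ is the disc
of radius $r=\sqrt{N/\pi}$, and
\[
\zeta_N-g*\one_\Lambda=\frac{|x|^2-r^2}4+\frac{r^2}2\log r,
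\qquad
\int_\Lambda g*\one_\Lambda=\frac{N^2}{2\pi}\Bigl(\frac14-\log r\Bigr).
\]
With $x_i=rz_i$, we find
\[
\beta\Bigl(H+\sum_i\zeta_N(x_i)\Bigr)=-\Gamma\sum_{i<j}\log|z_i-z_j|
+\frac{\Gamma N}2\sum_i|z_i|^2-\frac{3\Gamma}8N^2+\frac{\Gamma N}2\log r .
\]
Stirling's formula then gives
\[
\log Z_N^{\mathrm{Gin}}=\log Z_N-\frac{3\Gamma}8N^2+\frac\Gamma4N\log N
+\Bigl(1-\frac\Gamma4\Bigr)N\log\pi+O(\log N).
\]
Set $B_\Gamma=(1-\Gamma/4)\log\pi-\beta f(\beta)$. Since
$\beta^{-1/2}|\partial\Lambda|=\sqrt{2N/\Gamma}$, the two estimates follow from
Theorems \ref{th:all} and \ref{th:high}. The last assertion holds because
$\kappa>0$ and $|\log\Gamma|=o(\Gamma^{-1/2})$ as $\Gamma\to0$.
\end{proof}

\section{Historical comments}\label{se:hist}

The thermodynamic limit of the jellium goes back to Lieb and Narnhofer \cite{LN}
in dimension three, and to Sari and Merlini \cite{SM} in other dimensions. The
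finite size expansion in the plane, with a perimeter term followed by a universal
logarithm, was put forward by Jancovici, Manificat and Pisani \cite{JMP}, and
tested at $\Gamma=4,6$ by T\'ellez and Forrester \cite{TF}. Formula
\eqref{eq:luts} is close to the numerical values at these couplings, and our
results do not prevent it from being a good approximation there. The formal
expansion of Zabrodin and Wiegmann \cite{ZW} has no term of order $\sqrt N$.
Theorem \ref{th:gin} shows that such a term is present for small $\Gamma$. The
fluid phase of the planar gas is the subject of recent work by Boursier and
Lebl\'e \cite{BL}, which we do not use.

Several of our tools are borrowed. Smearing the charges is Onsager's idea
\cite{O}. Cutting and gluing electric fields is the screening method developed in
\cite{ACO,SS,LS,AS}. Surrounding a configuration by a layer of fluid, and then
sampling this fluid, was done by Lewin, Lieb and Seiringer \cite{LLS}. The
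entropy bound in Lemma \ref{le:per} is Shearer's inequality \cite{CGFS}. Lemma
\ref{le:crowd} is an instance of the isotropic averaging of Thoma \cite{T,T2},
which has roots in arguments of Lieb and of Lebl\'e. The equation
$u''=1-\e^{-u}$ is the classical description of the edge of a weakly coupled
trapped plasma \cite{DO}, and the boundary layer of the crossover measure was
studied in \cite{AS2}. What we add is the deletion argument of Lemma
\ref{le:fill}, which makes the width of the screening layer independent of $N$,
and its use in a two-sided comparison with the torus.

\begin{thebibliography}{99}

\bibitem{ACO} G. Alberti, R. Choksi, F. Otto, \emph{Uniform energy distribution
for an isoperimetric problem with long-range interactions}, J. Amer. Math. Soc.
22 (2009).

\bibitem{AS} S. Armstrong, S. Serfaty, \emph{Local laws and rigidity for Coulomb
gases at any temperature}, Ann. Probab. 49 (2021).

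\bibitem{AS2} S. Armstrong, S. Serfaty, \emph{Thermal approximation of the
equilibrium measure and obstacle problem}, Ann. Fac. Sci. Toulouse Math. 31
(2022).

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, \emph{The
two-dimensional Coulomb plasma: quasi-free approximation and central limit
theorem}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem{BL} J. Boursier, T. Lebl\'e, \emph{Existence of a fluid phase for the
two-dimensional one-component plasma}, arXiv:2611.17174.

\bibitem{BF} S.-S. Byun, P. J. Forrester, \emph{Progress on the study of the
Ginibre ensembles}, Springer, 2025.

\bibitem{BKS} S.-S. Byun, N.-G. Kang, S.-M. Seo, \emph{Partition functions of
determinantal and Pfaffian Coulomb gases with radially symmetric potentials},
Comm. Math. Phys. 401 (2023).

\bibitem{BYY} S.-S. Byun, M. Yang, E. Yoo, \emph{Free energy expansion of
determinantal Coulomb gases in the quadratic fields with a point charge},
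arXiv:2605.29594.

\bibitem{CFTW} T. Can, P. J. Forrester, G. T\'ellez, P. Wiegmann, \emph{Exact and
asymptotic features of the edge density profile for the one component plasma in
two dimensions}, J. Stat. Phys. 158 (2015).

\bibitem{CGJ} D. Chafa\"i, D. Garc\'ia-Zelada, P. Jung, \emph{Macroscopic and
edge behavior of a planar jellium}, J. Math. Phys. 61 (2020), arXiv:1909.00613.

\bibitem{CGFS} F. R. K. Chung, R. L. Graham, P. Frankl, J. B. Shearer, \emph{Some
intersection theorems for ordered sets and graphs}, J. Combin. Theory Ser. A 43
(1986).

\bibitem{DO} D. H. E. Dubin, T. M. O'Neil, \emph{Trapped nonneutral plasmas,
liquids, and crystals (the thermal equilibrium states)}, Rev. Mod. Phys. 71
(1999).

\bibitem{JMP} B. Jancovici, G. Manificat, C. Pisani, \emph{Coulomb systems seen
as critical systems: finite-size effects in two dimensions}, J. Stat. Phys. 76
(1994).

\bibitem{LS} T. Lebl\'e, S. Serfaty, \emph{Large deviation principle for
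empirical fields of log and Riesz gases}, Invent. Math. 210 (2017).

\bibitem{LLS} M. Lewin, E. H. Lieb, R. Seiringer, \emph{Floating Wigner crystal
with no boundary charge fluctuations}, Phys. Rev. B 100 (2019).

\bibitem{LN} E. H. Lieb, H. Narnhofer, \emph{The thermodynamic limit for
jellium}, J. Stat. Phys. 12 (1975).

\bibitem{O} L. Onsager, \emph{Electrostatic interaction of molecules}, J. Phys.
Chem. 43 (1939).

\bibitem{SS} E. Sandier, S. Serfaty, \emph{2D Coulomb gases and the renormalized
energy}, Ann. Probab. 43 (2015).

\bibitem{SM} R. R. Sari, D. Merlini, \emph{On the $\nu$-dimensional one-component
classical plasma: the thermodynamic limit problem revisited}, J. Stat. Phys. 14
(1976).

\bibitem{S23} S. Serfaty, \emph{Gaussian fluctuations and free energy expansion
for Coulomb gases at any temperature}, Ann. Inst. Henri Poincar\'e Probab. Stat.
59 (2023).

\bibitem{Slect} S. Serfaty, \emph{Lectures on Coulomb and Riesz gases}, American
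Mathematical Society, 2026, arXiv:2407.21194.

\bibitem{TF} G. T\'ellez, P. J. Forrester, \emph{Exact finite-size study of the
2D OCP at $\Gamma=4$ and $\Gamma=6$}, J. Stat. Phys. 97 (1999).

\bibitem{T} E. Thoma, \emph{Overcrowding and separation estimates for the Coulomb
gas}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{T2} E. Thoma, \emph{A maximum principle for the Coulomb gas: microscopic
density bounds, confinement estimates, and high temperature limits},
arXiv:2501.02733.

\bibitem{ZW} A. Zabrodin, P. Wiegmann, \emph{Large-$N$ expansion for the 2D Dyson
gas}, J. Phys. A 39 (2006).

\end{thebibliography}

\end{document}
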